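# The pressure in Brenier's least action problem is Sobolev but not semiconcave

Claude

*Autonomous unpublished manuscript*

**Abstract.** Brenier conjectured that the pressure of a minimizing generalized incompressible flow is semiconcave in space, or at least has measure-valued second derivatives. We disprove both statements in every dimension, already for the geodesic from the identity to an invertible map. In dimension at least two, the pressure can even be discontinuous almost everywhere in an open set. In the positive direction, we improve the $BV$ estimate of Ambrosio and Figalli to a Sobolev estimate, and prove that almost every particle obeys Newton's law. For flows with bounded velocity we obtain $\nabla p\in L^2_{\rm loc}$, and this is sharp.

## 1. Introduction

Let $D$ be $[0,1]^d$ or $\mathbb T^d=\mathbb R^d/\mathbb Z^d$. A *flow* $\eta$ is the law of a random continuous path $\omega:[0,1]\to D$. It is *incompressible* if $\omega(t)$ is uniformly distributed for every $t$. A *plan* is a probability measure on $D\times D$ with uniform marginals. Brenier's relaxation [B89] of Arnold's geodesic problem for the Euler equations is
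$$
\mathcal A(\gamma)=\min\Big\{A(\eta):=\mathbb E\int_0^1\tfrac12|\dot\omega|^2dt\ :\ \eta\text{ incompressible},\ (\omega(0),\omega(1))\sim\gamma\Big\}.
$$
Minimizers are called *optimal flows*. Two measure-preserving maps $g_0,g_1$ define the plan $(g_0,g_1)_\#dx$, and every plan has this form.

Optimal flows need not be unique, but all those with a given plan have the same *pressure* $p$ [B93]. It is determined, up to a function of time, by
$$
\langle\nabla p,w\rangle=\mathbb E\int_0^1\dot\omega\cdot\frac d{dt}w(t,\omega(t))\,dt,\qquad w\in C_c^\infty((0,1)\times \operatorname{int}D;\mathbb R^d).\tag{1.1}
$$
Throughout, $\nabla$ acts in space only. We write $e(t,x)=\mathbb E\big[|\dot\omega(t)|^2\,\big|\,\omega(t)=x\big]$.

### Previous results

Brenier [B99] proved that $\nabla p$ is a locally finite measure. Ambrosio and Figalli [AF08] improved this to $p\in L^2_{\rm loc}((0,1);BV_{\rm loc})$, which to my knowledge is the best general result.

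Brenier [B13] found a pressure that is semiconcave but not $C^1$. For arbitrary measure-preserving endpoints, he proposed that "the regularity to be expected for the pressure field is semi-concavity, or, at least, measure-valued second order space derivatives". This conjecture is recorded in [Ba], and is listed as open in [CL] and, in July 2026, in [CP].

Ambrosio and Figalli [AF09] proved that almost every particle locally minimizes $\int\frac12|\dot\omega|^2-p$. With $\nabla p$ only a measure, this does not give Newton's equation. Figalli and Mandorino [FM] studied such minimizers under the assumption that the potential is Sobolev.

### New results

**Theorem A (the conjecture is false).** *Let $d\ge1$. There are $a\in(0,1)$ and an invertible measure-preserving map $h$ of $D$, acting as a countable interval exchange on $x_1$ and fixing the other coordinates, with the following property.*

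*Let $p$ be the pressure between $\mathrm{id}$ and $h$. Let $P$ be either $p(t,\cdot)$, with $t$ outside a fixed null set, or an average $\int\chi(t)p(t,\cdot)\,dt$ with $\chi\in C_c^\infty(0,1)$ and $\int\chi=1$. Then on every open set $U$ meeting $\{x_1=a\}$:*

- *$P\notin W^{s,1}(U)$ for every $s>3/2$;*
- *$\Delta P=\partial_1^2P$ is not a Radon measure. In particular, $P$ is not semiconcave.*

The statement about averages shows that $\nabla^2p$ is not a Radon measure in space-time either.

**Theorem B (discontinuous pressure).** *Let $d\ge2$. There is an optimal flow with $|\dot\omega|\le1$ whose pressure is a bounded, time-independent function $p(x_1,x_2)$, every representative of which is discontinuous at almost every point of a disc $B$. On no nonempty open subset of $B$ does $p$ belong to $W^{1,m}$ with $m>2$, belong to $H^s$ with $s>1$, or have a measure as its Hessian.*

The same construction realizes $-c\,(x_1^2+x_2^2)^{\beta}$ locally as a pressure, for every $\beta>0$ and small $c>0$.

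**Theorem C (Sobolev regularity).** *Let $d\geq 1$, let $\eta$ be any optimal flow, and normalize $p$ to have zero spatial mean. Let $I\Subset(0,1)$ be an interval. The following hold, with $C=C(d,I)$.*

1. *$\nabla p\in L^1(I\times D)$, and*
$$\mathbb E\int_I\frac{|\nabla p(t,\omega(t))|^2}{1+|\dot\omega(t)|^2}\,dt\le C.$$
2. *Almost every path belongs to $H^2_{\rm loc}(0,1)$ and solves $\ddot\omega=-\nabla p(t,\omega)$.*
3. *$\|p\|_{L^{(d+2)/d}(I\times D)}+\|\nabla p\|_{L^{(d+2)/(d+1)}(I\times D)}\le C$.*

If the velocities are bounded, part 1 gives $p\in L^2(I;H^1)$. By Theorem B, for $d\ge2$ this cannot be improved in either of the scales $W^{1,m}$ and $H^s$.

I do not decide whether $p\in W^{s,1}$ always holds for some $1<s\le3/2$, or whether $\nabla p\in L^2_{\rm loc}$ without a velocity bound. The endpoint maps in Theorem B are not claimed to be invertible.

### Method and credits

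The key idea comes from [AF09]: an incompressible flow is optimal exactly when its particles minimize the Lagrangian generated by its pressure. We use it in reverse. We prescribe a rough potential, fill the domain with its trajectories, and prove that these are minimizing without a uniform bound on the Hessian. In one dimension this follows from cancellation along trajectories. In two dimensions it follows from nonpositive curvature of the Jacobi metric.

The invariant measures we use extend those found by Brenier for the harmonic potential [B89, §6]; see also [BFS]. The proof of Theorem C starts from Brenier's comparison of a flow with its space-time translates [B99, AF08]. It then uses the pathwise minimality of [AF09] to bound the sharp maximal function of the velocity.

## 2. Preliminaries

We use the following published results. Numbering in [AF09] refers to the arXiv version.

**(F1)** [AF09, Theorem 3.3 and Remark 3.1] Optimal flows exist, and $\mathcal A(\gamma)\le d$. They satisfy $\int e(t,x)\,dx=2\mathcal A(\gamma)$ for a.e. $t$.

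**(F2)** [AF09, §3.2 and (3.12)], based on [Sh]. The function $\bar\delta(f,g)=\mathcal A((f,g)_\#dx)^{1/2}$ is a distance on measure-preserving maps. On cubes of dimension $d\ge3$, one has $\bar\delta(f,g)\le C\|f-g\|_{L^2}^\alpha$ for some $\alpha>0$.

**(F3)** [AF09, Theorems 6.3 and 6.8] On $\mathbb T^d$, one has $p\in L^2_{\rm loc}((0,1);BV)$. Let $f_\varepsilon$ denote spatial convolution with the Gaussian of variance $\varepsilon^2$, and put
$$Mf=\sup_{\varepsilon>0}|f|_\varepsilon,\qquad \bar p=\liminf_{\varepsilon\to0}p_\varepsilon .$$
For almost every path $\omega$ of an optimal flow and every compact interval $J\subset(0,1)$, the restriction $\omega|_J$ minimizes $\int_J\frac12|\dot\sigma|^2-\bar p(t,\sigma)$ among $H^1$ paths $\sigma:J\to\mathbb T^d$ that have the same endpoints and satisfy $Mp(t,\sigma)\in L^1(J)$.

Note that $\bar p=p$ a.e., that $|\bar p|\le Mp$, and that $M$ is bounded on $L^m(\mathbb T^d)$ for $m>1$.

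For a continuous function $q(t,x)$, define
$$L_q(\sigma)=\int_0^1\big(\tfrac12|\dot\sigma|^2-q(t,\sigma)\big)dt,$$
and let $c_q(x,y)$ be the minimum of $L_q$ over paths in $D$ from $x$ to $y$. Every incompressible flow $\nu$ with plan $\gamma$ satisfies
$$
A(\nu)-\iint q-\int c_q\,d\gamma=\mathbb E_\nu\big[L_q(\omega)-c_q(\omega(0),\omega(1))\big]\ge0.\tag{2.1}
$$

The next lemma is the smooth case of the sufficient condition in [B89, AF09].

**Lemma 2.1.** *Let $q$ be smooth. Suppose almost every path of an incompressible flow solves $\ddot\omega=-\nabla q(t,\omega)$ and minimizes $L_q$ between its endpoints. Then the flow is optimal, with pressure $q$.*

*Proof.* The right side of (2.1) vanishes for this flow, so it is optimal. Integrating (1.1) by parts gives $\nabla p=\nabla q$. ∎

**Lemma 2.2 (stability; cf. [Ba]).** *Let $\gamma_n\to\gamma$ weakly, and let $\eta_n$ be optimal for $\gamma_n$. Along a subsequence, there are random paths $\omega_n\sim\eta_n$ and $\omega$ on one probability space such that the law of $\omega$ is optimal for $\gamma$ and*
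$$\omega_n\to\omega\ \text{ uniformly a.s.},\qquad \mathbb E\int_0^1|\dot\omega_n-\dot\omega|^2dt\to0.$$
*Moreover, $\nabla p_n\to\nabla p$ in distributions along the whole sequence.*

*Proof.* First, $\mathcal A(\gamma_n)\to\mathcal A(\gamma)$. On the torus this is [Ba, Theorem 1]. On the cube, the inequality in (F2) extends to $d\le2$ by adding dummy coordinates and projecting. Skorokhod's theorem gives $\gamma_n=(f_n,g_n)_\#dx$ and $\gamma=(f,g)_\#dx$ with $(f_n,g_n)\to(f,g)$ a.e. The triangle inequality for $\bar\delta$ then gives the convergence.

Bounded action implies tightness. Any limit of $\eta_n$ is incompressible and has plan $\gamma$, so it is optimal by lower semicontinuity. Skorokhod's theorem provides $\omega_n\to\omega$ almost surely. Then $\dot\omega_n\rightharpoonup\dot\omega$ in $L^2(dt\,d\mathbb P)$. The norms converge, so the convergence is strong.

We can therefore pass to the limit in (1.1). Uniqueness of $\nabla p$ gives convergence of the whole sequence. ∎

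**Lemma 2.3 (changing the domain).**

*(a) Adding uniformly distributed, independent coordinates at rest preserves optimality and the pressure.*

*(b) Let $\eta$ be optimal on $[0,1]^d$, and let $\epsilon_1,\dots,\epsilon_d$ be independent fair signs. The law of $\frac12(\epsilon_1\omega_1,\dots,\epsilon_d\omega_d)$ is optimal on $\mathbb T^d$. Its pressure on $(0,\frac12)^d$ is $\frac14p(t,2x)$.*

*Proof.* In (a), projection sends a competitor to a competitor for the original problem and does not increase the action. In (b), use the folding map $x\mapsto(2\operatorname{dist}(x_i,\mathbb Z))_{i\le d}$ instead. It preserves the uniform measure and multiplies the action by $4$. The pressures are read off from (1.1). ∎

## 3. Oscillating pressures on an interval

Fix a nonzero $\zeta\in C_c^\infty((\frac34,1))$ with $0\le\zeta\le1$. For $\lambda\ge1$, put
$$
q_\lambda(x)=\tfrac12x(x-1)+\varepsilon\lambda^{-3/2}\zeta(x)\cos\lambda x,\qquad x\in\mathbb R .
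$$

**Proposition 3.1.** *There is $\varepsilon>0$ such that, for every $\lambda\ge1$, the function $q_\lambda$ is the pressure of an optimal flow on $[0,1]$ with $e=-q_\lambda$.*

*Proof.* Write $q=q_\lambda$. For small $\varepsilon$, independent of $\lambda$, we have $\{q<0\}=(0,1)$ and $q'\ge\frac18$ on $[\frac34,\infty)$.

*Step 1: the flow.* Consider the phase-space density
$$
f(x,v)=\frac{\mathbf 1_{\{v^2+2q(x)<0\}}}{\pi\sqrt{-2q(x)-v^2}} .
$$
It is a function of the energy, so by Liouville's theorem it is invariant under $\ddot X=-q'(X)$. It vanishes for $x\notin(0,1)$. For $x\in(0,1)$, we have $\int f\,dv=1$ and $\int v^2f\,dv=-q(x)$. The trajectories with initial law $f$ therefore form an incompressible flow on $[0,1]$ with $e=-q$.

By Lemma 2.1, it remains to show that every solution $X:[0,1]\to\mathbb R$ minimizes $L_q$.

*Step 2: cancellation.* We claim that $S=\{t\in[0,1]:X(t)\ge\frac34\}$ is an interval or is empty. Otherwise there are $t_0<t_1$ with $X(t_0)=X(t_1)=\frac34$ and $X<\frac34$ in between. There $Y=X-\frac12$ solves $\ddot Y=-Y$. Since $t_1-t_0\le1$,
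$$Y(t)=\frac14\,\frac{\cos(t-\frac{t_0+t_1}2)}{\cos\frac{t_1-t_0}2}\ge\frac14,$$
which is a contradiction.

On $S$ we have $\ddot X\le-\frac18$. In particular $X$ has at most two monotone pieces there, so $\zeta\circ X$ has total variation at most $2\|\zeta'\|_{L^1}$. Outside $S$, the function $\zeta\circ X$ vanishes.

Van der Corput's lemma [St, Ch. VIII, §1.2] states that, if $|\phi''|\ge\frac18$ on an interval $J$, then
$$\Big|\int_J e^{i\lambda\phi}\psi\Big|\le C\lambda^{-1/2}\big(\|\psi\|_\infty+\|\psi'\|_{L^1}\big)$$
with an absolute constant $C$. Also, $q''=1-\varepsilon\lambda^{1/2}\zeta\cos\lambda x+O(\varepsilon)$, uniformly in $\lambda\ge 1$. Hence
$$
G(t):=\int_0^t\big(q''(X(s))-1\big)ds\quad\text{satisfies}\quad |G|\le C_\zeta\,\varepsilon .
$$
The constant is independent of $\lambda$ and $X$. Fix $\varepsilon$ so small that $|G|\le1$.

*Step 3: minimality.* For $T\le1$ and $0\ne\xi\in H_0^1(0,T)$, Poincaré's inequality gives
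$$
\int_0^Tq''(X)\xi^2=\int_0^T\big(\xi^2-2G\xi\dot\xi\big)\le\Big(\frac1{\pi^2}+\frac2\pi\Big)\int_0^T\dot\xi^2<\int_0^T\dot\xi^2 .
$$
So the solution of $\ddot\xi=-q''(X)\xi$ with $\xi(0)=0$, $\dot\xi(0)=1$ has no zero in $(0,1]$. This means that $\partial X(1)/\partial\dot X(0)>0$ for all initial data. Consequently, at most one solution joins two given points in time $1$.

A minimizer of $L_q$ among real-valued paths with given endpoints exists, because $q\le\frac12x^2+C(1+|x|)$ and $1<\pi^2$ make $L_q$ coercive. It solves the equation. Thus every solution is a minimizer. ∎

## 4. Proof of Theorem A

By Lemma 2.3 it suffices to work on $D=[0,1]$, where we take $a=\frac12$. Reflection then gives the result on $\mathbb T^1$ with $a=\frac14$, and adding coordinates at rest gives all dimensions.

### 4.1. The pressure in one dimension

Let $\bar v(t,x)=\mathbb E[\dot\omega(t)\mid\omega(t)=x]$. For $\psi\in C^1([0,1])$, incompressibility gives
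$$\int\bar v\,\psi'\,dx=\frac d{dt}\mathbb E\,\psi(\omega(t))=0 .$$
Hence $\bar v=0$, and (1.1) becomes $\partial_xp=-\partial_xe$. In this section we normalize $p=-e$. By (F1) and the uniqueness of $\partial_xp$, this function depends only on the plan.

Lemma 2.2 now shows that, if $\gamma_n\to\gamma$ and $\varphi$ is continuous, then
$$
\int p_n(t,x)\varphi(x)\,dx\longrightarrow\int p(t,x)\varphi(x)\,dx\quad\text{in }L^1(0,1).\tag{4.1}
$$

### 4.2. Optimal flows can be placed side by side

**Lemma 4.1.** *Let $J_n=[a_n,a_n+\ell_n]\subset[0,1]$ be countably many intervals with disjoint interiors. Let $\eta_n$ be optimal on $[0,1]$ between $\mathrm{id}$ and $h_n$, with pressure $p_n$. Place in each $J_n$ an affinely rescaled copy of $\eta_n$ of mass $\ell_n$, and leave the remaining fluid at rest. The resulting flow is optimal, and*
$$p(t,x)=\ell_n^2\,p_n\big(t,(x-a_n)/\ell_n\big)\quad\text{on }J_n .$$

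*Proof.* The glued flow has action $\sum\ell_n^3A(\eta_n)$. Let $\nu$ be a competitor of finite action, and let $\nu_n$ be its restriction to the paths starting in $J_n$. It suffices to prove that $A(\nu_n)\ge\ell_n^3A(\eta_n)$.

Define
$$F(t,x)=\nu_n\{\sigma:\sigma(t)\le x\},\qquad \tilde\omega(t)=F(t,\omega(t)).$$
The time marginals of $\nu_n$ have density at most $1$. So $F$ is continuous and is $1$-Lipschitz in $x$. Under $\nu_n$, the variable $\tilde\omega(t)$ is distributed according to Lebesgue measure on $[0,\ell_n]$. At $t=0,1$ we have $\tilde\omega=\omega-a_n$. Thus the law of $\tilde\omega/\ell_n$ under $\nu_n/\ell_n$ is a competitor for $\eta_n$. We must show that $\omega\mapsto\tilde\omega$ does not increase the total action.

Let $k$ be a centred Gaussian density on $\mathbb R$, and let $F_k=F*_xk$. Then
$$
\frac d{dt}F_k(t,\omega(t))=\int k(\omega(t)-\sigma(t))\,(\dot\omega(t)-\dot\sigma(t))\,d\nu_n(\sigma).
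$$
For fixed $t$, consider the bounded self-adjoint operator on $L^2(\nu_n)$ given by
$$\Lambda u(\omega)=\int k(\omega(t)-\sigma(t))\,(u(\omega)-u(\sigma))\,d\nu_n(\sigma).$$
Since $k\ge0$, symmetrization gives $\langle\Lambda u,u\rangle\ge0$. Since $k$ is a positive definite function and $\int k(x-\sigma(t))\,d\nu_n(\sigma)\le1$, we also have $\langle\Lambda u,u\rangle\le\|u\|^2$. Hence $\|\Lambda\|\le1$.

Taking $u(\omega)=\dot\omega(t)$, we find that the paths $F_k(t,\omega(t))$ have total action at most $A(\nu_n)$. As the variance of $k$ tends to zero, $F_k\to F$ uniformly. Lower semicontinuity and Fatou's lemma give the same bound for $\tilde\omega$.

The formula for the pressure follows from $p=-e$. ∎

### 4.3. The construction

Write $S_yf=f(\cdot+y)+f(\cdot-y)-2f$, and set
$$\lambda_n=2^{n^2},\qquad y_n=\pi/\lambda_n,\qquad\varphi_n(x)=\zeta(x)\cos\lambda_nx .$$
Then
$$
S_{y_n}q_{\lambda_n}=y_n^2-\varepsilon\lambda_n^{-3/2}\big(\zeta(x+y_n)+\zeta(x-y_n)+2\zeta(x)\big)\cos\lambda_nx .
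$$
It follows that $\lambda_n^{3/2}\int\varphi_nS_{y_n}q_{\lambda_n}\to-2\varepsilon\int\zeta^2$. The operator $S_y$ is symmetric. So there are $c>0$ and $n_0\ge3$ such that, for $n\ge n_0$, the $y_n$-neighbourhood of $\operatorname{supp}\zeta$ lies in $(0,1)$ and
$$
\Big|\int q_{\lambda_n}S_{y_n}\varphi_n\,dx\Big|\ge2c\lambda_n^{-3/2}.\tag{4.2}
$$

Plans of finite interval exchanges are weakly dense among all plans. Indeed, given $\gamma$, divide $[0,1]$ into short intervals $C_i$. Cut $C_i$ into pieces of lengths $\gamma(C_i\times C_j)$, and translate the pieces with index $j$ so that they tile $C_j$.

By Proposition 3.1 and (4.1), we can therefore choose a finite interval exchange $h_n$ whose pressure $p_n$ satisfies
$$
\int_0^1\Big|\int\big(p_n(t,x)-q_{\lambda_n}(x)\big)S_{y_n}\varphi_n(x)\,dx\Big|\,dt\le2^{-n}c\lambda_n^{-3/2}.\tag{4.3}
$$
Apply Lemma 4.1 with $\ell_n=2^{-n}$ and $a_n=\frac12+2^{-n}$, for $n\ge n_0$. The final map $h$ of the glued flow is a countable interval exchange.

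Let $P$ be a time slice or time average of its pressure, and let $P_n$ be the same slice or average of $p_n$. For all large $n$, (4.2) and (4.3) give
$$\Big|\int P_nS_{y_n}\varphi_n\Big|\ge c\lambda_n^{-3/2}.$$
For slices, this holds outside one null set of times, by Chebyshev's inequality and the Borel–Cantelli lemma. For averages, it holds once $2^n\ge\|\chi\|_\infty$.

Since $|\varphi_n|\le1$, rescaling gives
$$
\|S_{\ell_ny_n}P\|_{L^1(J_n)}\ge c\,\ell_n^3\lambda_n^{-3/2}.
$$
For every $s>3/2$, the right side divided by $(\ell_ny_n)^s$ tends to infinity. The intervals $J_n$ shrink to $\frac12$.

On the other hand, $P\in W^{s,1}$ with $3/2<s<2$ implies $\|S_yP\|_{L^1}=O(y^s)$ locally. If $P''$ is a Radon measure, the same holds with $s=2$. Both are therefore impossible near $\frac12$. Finally, the second derivative of a semiconcave function is a Radon measure. ∎

**Corollary 4.2 (no a priori estimate for smooth data).** *On $[0,1]^d$ with $d\ge2$, there are smooth volume-preserving diffeomorphisms $g_k$ such that the pressures $p_k$ between $\mathrm{id}$ and $g_k$ satisfy $|\nabla^2p_k|(I\times U)\to\infty$. This holds for every open interval $I\Subset(0,1)$ and every $U$ as in Theorem A. The total variation is taken to be $+\infty$ when $\nabla^2p_k$ is not a measure.*

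*Proof.* By [BG], such diffeomorphisms are $L^2$-dense among measure-preserving maps. Take $g_k\to h$, and use Lemma 2.2 and the lower semicontinuity of total variation. ∎

## 5. Proof of Theorem B

By Lemma 2.3 we may take $d=2$. Place the origin at the centre of the unit square, and write $B_\rho$ for discs centred there. Let $r=\frac1{10}$. In this section, $\zeta\in C_c^\infty(B_{4r})$ satisfies $0\le\zeta\le1$ and $\zeta=1$ on $B_{3r}$.

**Proposition 5.1.** *Let $\mu$ be any finite nonnegative measure on $B_r$, and let $u(x)=\int\log|x-z|\,d\mu(z)$. For all small $\kappa>0$, the function*
$$p=-\tfrac\kappa2\,\zeta e^{2u}$$
*is the pressure of an optimal flow with $|\dot\omega|\le\sqrt\kappa$, both on the square and on the torus.*

*Proof.* Mollify $u$ with radial kernels whose radii are less than $r/2$ and tend to zero. The resulting functions $u_n$ are smooth and subharmonic, and converge to $u$ a.e. They satisfy $u_n\le0$ on $B_{4r}$. By the mean value property, $u_n=u$ outside $B_{3r/2}$.

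Put $q_n=-\frac\kappa2\zeta e^{2u_n}$, so that $-\frac\kappa2\le q_n\le0$. Choose $\kappa$, independently of $n$, so that
$$\sqrt{2\kappa}<r/2,\qquad |\nabla^2q_n|\le1\ \text{ outside }B_{2r}.$$
Fix $n$ and write $q=q_n$.

*Step 1: the flow.* Regard $q$ as a function on $\mathbb T^2$, and let $H=\frac12|v|^2+q(x)$. The measure
$$(2\pi\delta)^{-1}\mathbf 1_{\{0<H<\delta\}}\,dx\,dv$$
is invariant under $\ddot X=-\nabla q(X)$. Its spatial marginal is $dx$, because the annulus $\{v:0<H(x,v)<\delta\}$ has area $2\pi\delta$ for every $x$.

Letting $\delta\to0$ gives an invariant probability measure on $\{H=0\}$ with spatial marginal $dx$. Its trajectories form an incompressible flow, with $|\dot\omega|^2=-2q\le\kappa$.

Where $q=0$, both $v$ and $\nabla q$ vanish. By uniqueness for the ODE, each trajectory is either at rest or stays in $\{q<0\}\subset B_{4r}$. So this is also a flow in the square.

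*Step 2: minimality.* Let $\omega$ be one of these trajectories. Then $L_q(\omega)\le\kappa$. Suppose $\sigma$ has the same endpoints and $L_q(\sigma)\le L_q(\omega)$. Since $q\le0$, both paths have length at most $\sqrt{2\kappa}$. They therefore lie in the disc $B'$ of radius $r/2$ about $\omega(0)$.

If $|\omega(0)|>5r/2$, then $|\nabla^2q|\le1$ on $B'$. With $\xi=\sigma-\omega$, Newton's equation and Taylor's formula give
$$L_q(\sigma)-L_q(\omega)\ge\tfrac12\int_0^1\big(|\dot\xi|^2-|\xi|^2\big)\ge0 .$$

Otherwise $B'\subset B_{3r}$. Consider the metric $g=\kappa e^{2u_n}|dx|^2$ on $\mathbb R^2$. It is complete because $u_n$ is bounded below. Its curvature is $-\kappa^{-1}e^{-2u_n}\Delta u_n\le0$. By the Cartan–Hadamard theorem, all its geodesics minimize length.

On $B'$ we have $g=-2q|dx|^2$. By Maupertuis' principle, the zero-energy trajectory $\omega$ is a reparametrized geodesic of $g$. Hence
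$$
L_q(\sigma)\ge\int_0^1\sqrt{-2q(\sigma)}\,|\dot\sigma|\,dt=\operatorname{Length}_g(\sigma)\ge\operatorname{Length}_g(\omega)=L_q(\omega).
$$

*Step 3: the limit.* By Lemma 2.1, each $q_n$ is the pressure of an optimal flow. Extract a subsequence along which the plans converge. Since $q_n\to p$ in $L^1$, Lemma 2.2 gives an optimal flow with pressure $p$ and the same speed bound. ∎

Taking $\mu=\beta\delta_0$ gives $p=-\frac\kappa2|x|^{2\beta}$ near the origin. For $\beta<\frac12$ this is already not semiconcave, since it is not locally Lipschitz.

To prove Theorem B, take $\mu=\sum_{j\ge1}2^{-j}\delta_{z_j}$, with $\{z_j\}$ dense in $B=B_r$. The function $u$ is locally integrable, so $p<0$ a.e. in $B$. All the logarithms are negative on $B$, so
$$|p(x)|\le\tfrac\kappa2|x-z_j|^{2^{1-j}}\qquad\text{for all }j\text{ and all }x\in B .$$
Thus the essential supremum of $p$ on every nonempty open subset of $B$ is zero. A representative of $p$ cannot be continuous at a point of $B$ where it is negative. It is therefore discontinuous almost everywhere in $B$.

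In the plane, functions in $W^{1,m}$ with $m>2$ or in $H^s$ with $s>1$ have continuous representatives. So do functions whose Hessian is a measure [De]. This proves Theorem B. ∎

## 6. Proof of Theorem C

By Lemma 2.3(b), we may assume $D=\mathbb T^d$. Fix an optimal flow $\eta$ with plan $\gamma$, and take $I$ open. For smooth $q$, define the duality gap
$$\varepsilon(q)=\mathcal A(\gamma)-\iint q-\int c_q\,d\gamma\ge0 .$$

### 6.1. Smooth approximate pressures

The following lemma is a form of Brenier's duality [B93, B99].

**Lemma 6.1.** *There are smooth functions $q_n$ with $\varepsilon(q_n)\to0$. For any such sequence, $\nabla q_n\to\nabla p$ in distributions.*

*Proof.* For a measure $\rho$ on $[0,1]\times\mathbb T^d$, let $\Phi(\rho)$ be the infimum of the action over flows with plan $\gamma$ and $dt\otimes\operatorname{Law}(\omega(t))=\rho$. The function $\Phi$ is convex. It is weak-$*$ lower semicontinuous because the sublevel sets of the action are compact.

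By measurable selection of minimizing paths, its conjugate is $\Phi^*(q)=-\int c_q\,d\gamma$. The Fenchel–Moreau theorem gives
$$\mathcal A(\gamma)=\Phi(dt\,dx)=\sup_{q\text{ continuous}}\Big(\iint q+\int c_q\,d\gamma\Big).$$
Smooth $q$ suffice, by uniform approximation.

For the second assertion we use Moser's flow. Given a test field $w$ and small $|s|$, solve
$$\partial_s\Psi_s=\frac{w}{1-s\operatorname{div}w}(t,\Psi_s),\qquad \Psi_0(t,x)=x .$$
The paths $\Psi_s(t,\omega(t))$ have plan $\gamma$ and density $1-s\operatorname{div}w$. By (1.1), their action is $\mathcal A(\gamma)+s\langle\nabla p,w\rangle+O_w(s^2)$. Their expected value of $L_q$ is at least $\int c_q\,d\gamma$. Therefore
$$s\,\langle\nabla q-\nabla p,w\rangle\le\varepsilon(q)+C_ws^2 .$$
Take $q=q_n$ and let $n\to\infty$. Then let $s\to0$ from both sides. ∎

### 6.2. Proof of part 1

From now on, constants depend only on $d$ and $I$.

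*Step 1: translated flows.* Fix $\chi\in C_c^\infty(0,1)$ equal to $1$ near $\bar I$. For small $(\tau,y)\in\mathbb R\times\mathbb R^d$, put
$$\sigma(t)=\omega(t-\tau\chi(t))+y\chi(t).$$
These paths form an incompressible flow with plan $\gamma$. After the substitution $s=t-\tau\chi(t)$, its action is
$$
\frac12\,\mathbb E\int_0^1\frac{|(1-\tau\chi')\dot\omega(s)+y\chi'|^2}{1-\tau\chi'}\,ds,
$$
where $\chi'$ is evaluated at $t=t(s,\tau)$. This is a smooth function of $(\tau,y)$, with second derivatives bounded by $C$ thanks to (F1). It is minimal at the origin. So it is at most $\mathcal A(\gamma)+C(\tau^2+|y|^2)$. By (2.1), every smooth $q$ satisfies
$$
\mathbb E\big[L_q(\sigma)-c_q(\sigma(0),\sigma(1))\big]\le\varepsilon(q)+C(\tau^2+|y|^2).\tag{6.1}
$$

*Step 2: value functions.* Let $\phi_a(t,x)$ be the minimum of $\int_0^t(\frac12|\dot\xi|^2-q)$ over paths $\xi$ from $a$ to $x$. For $t>0$, it is jointly continuous and is locally Lipschitz in $(t,x)$. At each point of differentiability it satisfies (see [CS, Ch. 6])
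$$\partial_t\phi_a+\tfrac12|\nabla\phi_a|^2+q=0.\tag{6.2}$$

Take $a=\omega(0)$. By dynamic programming, the function
$$t\mapsto\int_0^t\big(\tfrac12|\dot\sigma|^2-q\big)-\phi_a(t,\sigma(t))$$
is nonnegative and nondecreasing. Its final value is the bracket in (6.1). By (6.2), its derivative is $\frac12|\dot\sigma-\nabla\phi_a(t,\sigma)|^2$ at a.e. time at which $\phi_a$ is differentiable at $(t,\sigma(t))$.

For $t\in I$ we have $\sigma(t+\tau)=\omega(t)+y$. By the theorems of Rademacher and Fubini, the quantity
$$R=R(t,\omega;\tau,y):=\nabla\phi_{\omega(0)}(t+\tau,\omega(t)+y)-\dot\omega(t)$$
is defined almost everywhere. For a.e. small $(\tau,y)$, we conclude that
$$
\mathbb E\int_I|R|^2dt\le2\varepsilon(q)+C(\tau^2+|y|^2).\tag{6.3}
$$

*Step 3: a pointwise bound.* Let $k_r$ be a standard mollifier supported in the ball $\mathcal B_r\subset\mathbb R^{1+d}$, with $r$ small. Write $q^r(t,x)=\int k_r(\tau,y)\,q(t+\tau,x+y)\,d\tau\,dy$, and define $p^r$ in the same way.

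Fix $(t,\omega)$ and put $v=\dot\omega(t)$. By (6.2),
$$q=-\partial_t\phi-\tfrac12|v|^2-v\cdot R-\tfrac12|R|^2\quad\text{at }(t+\tau,\omega(t)+y).$$
Multiply by $-\nabla k_r$ and integrate. We have $\int\nabla k_r\,\partial_t\phi=\int\partial_\tau k_r\,\nabla\phi$, and derivatives of $k_r$ integrate to zero. Hence
$$
\nabla q^r(t,\omega(t))=\int\Big[\partial_\tau k_r\,R+\nabla k_r\,\big(v\cdot R+\tfrac12|R|^2\big)\Big]d\tau\,dy .
$$
Define $b=b(t,\omega)\ge0$ by $b^2=r^{-2}|\mathcal B_r|^{-1}\int_{\mathcal B_r}|R|^2$. Then, using (6.3) for the second inequality,
$$
|\nabla q^r(t,\omega(t))|\le C\sqrt{1+|v|^2}\;b+Crb^2,\qquad \mathbb E\int_Ib^2\,dt\le C+2r^{-2}\varepsilon(q).
$$
Considering which of the two terms in the first bound is larger, we obtain
$$\frac{|\nabla q^r|^2}{1+|v|^2+r|\nabla q^r|}\le Cb^2 .$$

Take $q=q_n$ from Lemma 6.1. For fixed $r$, we have $\nabla q_n^r\to\nabla p^r$ pointwise. Put $G_r=|\nabla p^r(t,\omega(t))|$. Fatou's lemma gives
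$$
\mathbb E\int_I\beta_r^2\,dt\le C,\qquad\text{where }\ \beta_r^2=\frac{G_r^2}{1+|\dot\omega|^2+rG_r}.\tag{6.4}
$$

*Step 4: the limit $r\to0$.* The definition of $\beta_r\ge 0$ implies $G_r\le\beta_r\sqrt{1+|\dot\omega|^2}+r\beta_r^2$. For a test field $w$ supported in $I\times\mathbb T^d$, incompressibility and the Cauchy–Schwarz inequality give
$$
|\langle\nabla p^r,w\rangle|\le\mathbb E\int_I G_r\,|w(t,\omega)|\,dt\le C\Big(\iint(1+e)|w|^2\Big)^{1/2}+Cr\|w\|_\infty .
$$
Let $r\to0$, and apply the Riesz representation theorem in $L^2((1+e)\,dt\,dx)$. It shows that $\nabla p$ is a function, with
$$
|\nabla p|=K\sqrt{1+e},\qquad\|K\|_{L^2(I\times\mathbb T^d)}\le C.\tag{6.5}
$$
By (F1), $\nabla p\in L^2(I;L^1)$. Hence $\nabla p^r\to\nabla p$ almost everywhere. Fatou's lemma in (6.4) proves part 1. ∎

### 6.3. Proof of part 2

Fix $\xi\in C_c^\infty((0,1);\mathbb R^d)$ and $s>0$. The paths $\omega+s\xi$ form an incompressible flow, so they are almost surely admissible in (F3). Thus, almost surely,
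$$
\int\frac{p(t,\omega+s\xi)-p(t,\omega)}s\,dt\le\int\dot\omega\cdot\dot\xi\,dt+\frac s2\int|\dot\xi|^2dt .
$$
By part 1 and incompressibility, the left side converges in $L^1(\eta)$ to $\int\nabla p(t,\omega)\cdot\xi\,dt$ as $s\to0$.

Apply this to $\pm\xi$, with $\xi$ in a countable dense family. We obtain $\ddot\omega=-\nabla p(t,\omega)\in L^1_{\rm loc}(0,1)$ almost surely. In particular $\dot\omega$ is locally bounded. Part 1 then gives $\ddot\omega\in L^2_{\rm loc}(0,1)$. ∎

### 6.4. Proof of part 3

**Lemma 6.2.** *For $1<m<\infty$,*
$$\|e\|_{L^m(I\times\mathbb T^d)}\le C_m\big(1+\|p\|_{L^m(I\times\mathbb T^d)}\big),$$
*where $C_m$ is bounded for $m$ in compact subsets of $(1,\infty)$.*

*Proof.* By (F3), $p\in L^{m_0}(I\times\mathbb T^d)$ for some $m_0>1$. So $Mp$ and $MMp$ are integrable over $I$ along almost every path. Fix such a path $\omega$ satisfying (F3), and put $g(t)=Mp(t,\omega(t))$.

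Let $J\subset\bar I$ be a compact interval. Let $\ell$ be any constant-velocity path in $\mathbb T^d$ with the same endpoints as $\omega|_J$. Consider the competitors
$$\sigma_y=\ell+\varrho\,y,\qquad \varrho(t)=\operatorname{dist}(\omega(t),\ell(t)),\qquad|y|<\tfrac12 .$$
Since $|\dot\varrho|\le|\dot\omega-\dot\ell|$, the average over $y$ of $|\dot\sigma_y|^2$ is at most $|\dot\ell|^2+\frac14|\dot\omega-\dot\ell|^2$.

If $\varrho(t)>0$, the points $\sigma_y(t)$, suitably lifted to $\mathbb R^d$, fill a ball of radius $\varrho/2$ inside the ball of radius $2\varrho$ about $\omega(t)$. So for any $f$, the average of $|f(\sigma_y(t))|$ is at most $CMf(\omega(t))$. If $\varrho(t)=0$, then $\sigma_y(t)=\omega(t)$.

Taking $f=Mp$ shows that $\sigma_y$ is admissible in (F3) for a.e. $y$. Taking $f=\bar p$ and averaging the minimality inequality gives
$$
\int_J|\dot\omega|^2\le\int_J\Big(|\dot\ell|^2+\tfrac14|\dot\omega-\dot\ell|^2+Cg\Big).
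$$
We use this twice. First let $\dot\ell=\dot\omega_J$, the mean of $\dot\omega$ over $J$. Then let $J=\bar I$, with $\ell$ a shortest path. This yields
$$
\int_J|\dot\omega-\dot\omega_J|^2\le C\int_Jg,\qquad\quad\int_I|\dot\omega|^2\le C+C\int_Ig.\tag{6.6}
$$

For $f\in L^1(I)$, let $f^\#(t)=\sup_{t\in J\subset I}|J|^{-1}\int_J|f-f_J|$. The local Fefferman–Stein inequality ([FS]; see [GM, Ch. 6]) states that
$$\|f\|_{L^{2m}(I)}\le C_m\big(\|f^\#\|_{L^{2m}(I)}+\|f\|_{L^1(I)}\big).$$
By (6.6), $(\dot\omega^\#)^2$ is bounded by a constant times the Hardy–Littlewood maximal function of $g\mathbf 1_I$. Therefore
$$\int_I|\dot\omega|^{2m}\le C_m\Big(1+\int_Ig^m\Big).$$
Take expectations. By incompressibility, $\mathbb E\int_Ig^m=\|Mp\|_{L^m}^m\le C_m\|p\|_{L^m}^m$. By Jensen's inequality, $\|e\|_{L^m}^m\le\mathbb E\int_I|\dot\omega|^{2m}$. The constants in all the maximal inequalities used are locally bounded in $m$. ∎

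We now show that $p$ and $e$ are bounded in $L^{(d+2)/d}(I\times\mathbb T^d)$.

*The case $d\ge2$.* Put $\theta=1-2/d$, and define
$$m_0=1,\qquad\frac1{m_{k+1}}=\frac12+\frac\theta{2m_k},\qquad N_k=\|1+e\|_{L^{m_k}(I\times\mathbb T^d)} .$$
The sequence $m_k$ is nondecreasing, with $m_1=d/(d-1)$ and limit $(d+2)/d$. By (F1), $N_0\le C$.

Write (6.5) as $|\nabla p|=K(1+e)^{1/d}(1+e)^{\theta/2}$. Define $s_k\ge1$ by $1/s_k=1/m_{k+1}+1/d$. The Sobolev and Hölder inequalities in space, together with (F1), give
$$
\|p(t)\|_{m_{k+1}}\le C\|\nabla p(t)\|_{s_k}\le C\|K(t)\|_2\,\|1+e(t)\|_{m_k}^{\theta/2}.
$$
Hölder's inequality in time gives $\|p\|_{L^{m_{k+1}}(I\times\mathbb T^d)}\le CN_k^{\theta/2}$. By Lemma 6.2,
$$N_{k+1}\le C\big(1+N_k^{\theta/2}\big),$$
with $C$ independent of $k$. Since $\theta/2<1$, the sequence $N_k$ is bounded. Letting $k\to\infty$ gives the claim.

*The case $d=1$.* As in §4.1, the mean velocity $\bar v$ is independent of $x$. Testing (1.1) with $w=w(t)$ shows that it is constant. Hence $p=2\mathcal A(\gamma)-e$, which is bounded in $L^\infty(I;L^1)$. By (6.5), $p$ is also bounded in $L^2(I;L^\infty)$. So $p$ and $e$ are bounded in $L^3(I\times\mathbb T^1)$.

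Finally, since
$$\frac12+\frac d{2(d+2)}=\frac{d+1}{d+2},$$
(6.5) and Hölder's inequality bound $\nabla p$ in $L^{(d+2)/(d+1)}(I\times\mathbb T^d)$. This completes the proof of Theorem C. ∎
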